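\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{ENDPOINT INEQUALITIES FOR SPHERICAL MAXIMAL FUNCTIONS
WITH AN ARBITRARY SET OF RADII}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Seeger, Wainger and Wright found conditions on the covering numbers of a set
of radii which are necessary for the spherical maximal operator to act from
$L^p(\R^d)$ to $L^{p,q}(\R^d)$, $1<p<d/(d-1)$. Their sufficiency for the strong
and the weak type was proved under a regularity assumption on the set
(Seeger, Tao, Wright) and has been conjectured in general.

We prove the conjecture for all sets of radii and all such $p$ in every
sufficiently high dimension. In the other dimensions we prove it for
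$1<p<p_0$, where $p_0>1$ is an absolute constant.
\end{abstract}


\section{Introduction}

Let
\begin{equation*}
A_tf(x)=\int_{S^{d-1}}f(x-t\omega)\,d\omega
\end{equation*}
be the mean value of $f$ over the sphere of radius $t$ with centre
$x\in\R^d$, $d\ge2$. A nonempty set $E\subset(0,\infty)$ defines the maximal
operator
\begin{equation*}
M_Ef(x)=\sup_{t\in E}|A_tf(x)|.
\end{equation*}

For $E=(0,\infty)$ this operator is bounded in $L^p$ exactly when
$p>d/(d-1)$ (E.~Stein \cite{Stein76}, J.~Bourgain \cite{Bourgain86}). Thinner
sets admit smaller exponents, and the critical exponent of each $E$ was found
by A.~Seeger, S.~Wainger and J.~Wright \cite{SWW95}. The behaviour at the
critical exponent depends on finer properties of $E$.

Let $N(E,\ell)$ be the least number of closed intervals of length $\ell$
which cover $E$. For $1<p<d/(d-1)$ put
\begin{equation*}
\beta=(d-1)(p-1),\quad E_k=2^{-k}E\cap[1,2),\quad
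w_k(i)=2^{-i\beta}N(E_k,2^{-i}),
\end{equation*}
so that $0<\beta<1$, and let
\begin{equation}\label{eqCondition}
C_{p,q}(E)=\sup_{j\in\mathbb{Z}}\Bigl(\sum_{i\ge0}w_{j+i}(i)^{q/p}\Bigr)^{1/q},
\quad p\le q\le\infty,
\end{equation}
with the usual change for $q=\infty$. It was shown in \cite{SWW97} that
$C_{p,q}(E)<\infty$ if and only if $M_E$ maps the \emph{radial} functions of
$L^p$ boundedly into the Lorentz space $L^{p,q}$.

For general functions A.~Seeger, T.~Tao and J.~Wright \cite{STW} proved the
same criterion, with $q=p$ and $q=\infty$, under an additional hypothesis:
roughly, each $E_k$ must split into few nearly equally spaced sets. This
covers convex sequences, but not sets of Cantor type. Without this hypothesis
the condition $C_{p,\infty}(E)<\infty$ was known to give only the restricted
weak type, by an argument of Bourgain (see \cite[Proposition 1.4]{STW}).
The question whether any regularity is needed was raised in \cite{STW}.
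J.~Roos and A.~Seeger \cite[Section 3]{RS} conjectured that it is not,
namely that\footnote{The letter $c$ stands for positive constants whose
values may change from place to place. We write $X\asymp Y$ when $X\le cY$
and $Y\le cX$.}
\begin{equation}\label{eqConjecture}
\|M_E\|_{L^p\to L^{p,\infty}}\asymp C_{p,\infty}(E)
\end{equation}
for every $E$, and that for $E\subset[1,2]$ the space $L^{p,\infty}$ here can
be replaced by $L^p$. The latter question is again stated as open in the
recent paper \cite{FLLRS}.

We follow the scheme by which I.~N.~Katkovskaya and V.~G.~Krotov \cite{KK}
passed from the weak to the strong type for the square root of the Poisson
kernel. They split the level sets of a maximal function according to the
largest scale at which the level is exceeded. Each piece is compared with a
piece of a level set of the Hardy--Littlewood function, taken at a higher
level that depends on the scale. After a change of the level the pieces
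reassemble, and nothing is lost in the number of scales. In our case a cube of
side $2^j$ at the level $2^m$ acts on spheres of radius about $2^k$ at the
level $2^{m-(k-j)(d-1)}$.

For spheres this scheme meets a new obstacle. The contributions of different
scales add up when one sphere passes through many nested cubes, and we have to
show that the centres of such spheres form a small set. This is a quantitative
statement of the type of Besicovitch's projection theorem \cite{Bes}. Such
statements were obtained by T.~Tao \cite{Tao} (see \cite{DT} for curves) and,
for Ahlfors regular sets, by D.~D\k{a}browski \cite{Dab1,Dab2}; the rates of
decay there are much slower than a power. A power rate for the four-corner
Cantor set is due to F.~Nazarov, Y.~Peres and A.~Volberg \cite{NPV}. We need a
power rate with no self-similarity, regularity or transversality, and with an
exponent independent of $d$. It is proved in lemmas \ref{lmMain} and
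\ref{lmDeep}.


\section{The main theorem and its proof}

We show that no regularity of $E$ is needed as long as $p$ is less than a
certain number which does not depend on the dimension.

\begin{theorem}\label{thMain}
There is an absolute constant $p_0>1$ with the following property. If $d\ge2$,
$1<p<\min\{p_0,d/(d-1)\}$ and $p\le q\le\infty$, then for every nonempty
$E\subset(0,\infty)$
\begin{equation*}
\|M_E\|_{L^p\to L^{p,q}}\asymp C_{p,q}(E),
\end{equation*}
where the constants depend only on $d$, $p$, $q$. In particular, for
$d\ge p_0/(p_0-1)$ this holds in the whole range $1<p<d/(d-1)$.
\end{theorem}

The norm is taken over continuous functions with compact support. So we may
assume that $E$ is countable, and then $M_E$ is defined on all of $L^p$.
The first two lemmas are standard.

\begin{lemma}\label{lmCover}
Let $\sigma$ be a finite measure on $\R$ and $\varepsilon>0$. The union of all
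nondegenerate intervals $P$ with $\sigma(P)>\varepsilon|P|$ has length at most
$2\sigma(\R)/\varepsilon$.
\end{lemma}

This is the weak type inequality for the Hardy--Littlewood function on the
line.

Up to the end of lemma \ref{lmAtoms} we assume that $E\subset[1,2)$ and that a
positive function $\varphi$ of $\ell=1,\frac12,\frac14,\dots$ satisfies, for
some $\gamma>0$,
\begin{equation}\label{eqGauge}
\ell N(E,\ell)\le\varphi(\ell),\qquad
2^{\gamma}\le\frac{\varphi(\ell)}{\varphi(\ell/2)}\le2^{1-\gamma}.
\end{equation}
The constants may depend on $d$ and $\gamma$, but not on $E$ or $\varphi$.
All cubes are dyadic, half-open and of side $\ell(Q)\le1$. For a family $\F$
of cubes we put $\varphi(\F)=\sum_{Q\in\F}\varphi(\ell(Q))$. As in \cite{STW},
the exceptional sets will be built from
\begin{equation}\label{eqStar}
Q^*=\{x:|x-y|\in E\text{ for some }y\in Q\},\qquad
|Q^*|\le c\varphi(\ell(Q)).
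\end{equation}
An \emph{atom} on a cube $W$ is a Borel function $b_W$ which vanishes outside
$W$, is orthogonal to polynomials of degree less than $d$, and satisfies
$|b_W|\le\ell(W)^{1-d}$.

\begin{lemma}\label{lmL2}
If $\W$ is a finite family of cubes of the same side $\ell$, then
$\|M_E\sum_{W\in\W}b_W\|_2^2\le c\varphi(\W)$.
\end{lemma}

{\bf Proof.} Write $b=\sum b_W$ as $\sum_{i\ge0}b^i$, where $\widehat{b^i}$ is
the restriction of $\widehat b$ to $2^{i-1}<|\xi|\le2^i$ (to $|\xi|\le1$ if
$i=0$). The decay of the Fourier transform of the spherical measure gives
$\|A_tb^i\|_2+2^{-i}\|\partial_tA_tb^i\|_2\le c2^{-i(d-1)/2}\|b^i\|_2$.
Covering $E$ by intervals of length $2^{-i}$ we get, as in
\cite[Lemma 2.2]{STW},
\begin{equation*}
\|M_Eb^i\|_2\le c\alpha_i\|b^i\|_2,\qquad
\alpha_i^2=2^{-i(d-2)}\varphi(2^{-i}).
\end{equation*}
By the Poincar\'e inequality on each $W$,
$\|b^i\|_2^2=\langle b,b^i\rangle\le c\ell^d\|b\|_2\|\nabla^db^i\|_2$. Thus
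$\|b^i\|_2\le c\min\{1,(2^i\ell)^d\}\|b\|_2$. Since
$2^{\gamma/2}\le\alpha_i/\alpha_{i+1}\le2^{(d-1)/2}$, the sum over $i$ is
controlled by the term with $2^{-i}=\ell$. It remains to note that
$\|b_W\|_2^2\le\ell^{2-d}$.

\medskip
The next two lemmas are about circles in the plane, and all constants in them
are absolute. Let $\Theta=[0,\pi]$ and $\xi(\theta)=(\cos\theta,\sin\theta)$.
Let $\mathcal{C}$ be the family of functions
\begin{equation*}
g(\theta)=z\cdot\xi(\theta)+\sqrt{r^2+(z\cdot\xi(\theta))^2},\qquad
z\in\R^2,\quad|z|\le\varepsilon_0,\quad\tfrac12\le r\le3,
\end{equation*}
where $\varepsilon_0$ is a small absolute constant. They describe circles in
polar coordinates. We write $\|u\|_G=\sup_G|u|$.

\begin{lemma}\label{lmMarkov}
There is a constant $a\ge1$ such that for any difference $u$ of two functions
from $\mathcal{C}$ and any interval $K\subset\Theta$
\begin{equation}\label{eqMarkov}
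|K|\,\|u'\|_K\le a\|u\|_K.
\end{equation}
Moreover,
\begin{equation}\label{eqRemez}
\|u\|_K\le c(\alpha)\|u\|_G\quad\text{if }G\subset K,\ |G|\ge\alpha|K|.
\end{equation}
\end{lemma}

{\bf Proof.} Let $\Delta=|z_1-z_2|+|r_1-r_2|$ be the distance between the
parameters. The function $u$ differs from $r_1-r_2+(z_1-z_2)\cdot\xi$ by
$O(\varepsilon_0\Delta)$ in $C^3$. Hence $|u|+|u'|+|u''|\asymp\Delta$ and
$|u'''|\le c\Delta$. The quadratic Taylor polynomial $P$ of $u$ at a point of
$K$ therefore satisfies
\begin{equation*}
\|P\|_K\ge c|K|^2\Delta,\qquad\|u-P\|_K+|K|\,\|u'-P'\|_K\le c|K|^3\Delta.
\end{equation*}
Both assertions hold for $P$ by the inequalities of Markov and Remez. So they
hold for $u$ when $|K|\le\kappa(\alpha)$, where $\kappa(\alpha)>0$ is small. A
longer $K$ contains an interval of length between $\kappa(\alpha)/2$ and
$\kappa(\alpha)$ in which $G$ has density at least $\alpha$. Then
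$\Delta\le c(\alpha)\|u\|_G$, and both assertions follow again (take $G=K$ for
the first one).

\medskip
A \emph{strip} $T$ is given by a function $g_T\in\mathcal{C}$ and a width
$\ell(T)>0$; its sections are
$T(\theta)=[g_T(\theta)-\ell(T),g_T(\theta)+\ell(T)]$. Let $0<\delta<1/2$. A
\emph{$\delta$-forest} consists of finite indexed families of strips
$\T_0,\dots,\T_m$, where each element of $\T_{k+1}$ has one parent in $\T_k$,
and
\begin{equation}\label{eqForest}
\ell(S)\le\delta\ell(T),\qquad\|g_S-g_T\|_\Theta\le\ell(T)/4
\end{equation}
whenever $S$ is a proper descendant of $T$.

Let $\Phi$ be a linear functional on $C(\Theta)$ of norm at most 2. For
$T\in\T_j$ and $k>j$ let $U_{T,k}(\Phi)$ be the union of the intervals
$[\Phi g_S-\ell(S),\Phi g_S+\ell(S)]$ over the descendants $S\in\T_k$ of $T$.
By (\ref{eqForest}) these sets decrease as $k$ grows. If $\Phi$ is the value at
$\theta$, we write $U_{T,k}(\theta)$, and we put
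$h_{T,k}(\theta)=|U_{T,k}(\theta)|$. Let $v_{T,k}$ be the supremum of
$|U_{T,k}(\Phi)|$ over the functionals
\begin{equation}\label{eqFunctionals}
\Phi_0g=\frac{g(0)+g(\pi)}2\quad\text{and}\quad
\Phi g=g(\theta)-\frac{g(\theta')+g(\theta'')}2,\quad
\theta,\theta',\theta''\in\Theta.
\end{equation}
Finally, with $\|\cdot\|$ denoting the norm of $L^2(\Theta)$, put
\begin{equation*}
\Gamma(j,k)=\sum_{T\in\T_j}\|h_{T,k}\|,\qquad V(j,k)=\sum_{T\in\T_j}v_{T,k}.
\end{equation*}
The triangle inequality gives $\Gamma(k,k+1)\ge\Gamma(0,m)$. We show that
these inequalities cannot all be close to equalities.

\begin{lemma}[main]\label{lmMain}
There is an absolute constant $\delta>0$ such that for every $\delta$-forest
$\T_0,\dots,\T_{10}$ with $V(4,5)\le\delta\,\Gamma(0,10)$
\begin{equation*}
\max_{0\le k\le9}\Gamma(k,k+1)\ge(1+\delta)\,\Gamma(0,10).
\end{equation*}
\end{lemma}

Steps 4 and 6 of the proof are quantitative versions of two arguments of
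Besicovitch \cite{Bes}: the one with density points in the set of directions,
and the fact that a curve cannot have two small projections. The use of an
interval in which almost all directions are good is suggested by
\cite{Dab1,Dab2}.

\medskip
{\bf Proof.} Suppose that the assertion fails. Then
\begin{equation*}
V(4,5)+\sum_{k=0}^9\bigl(\Gamma(k,k+1)-\Gamma(0,10)\bigr)\le11\delta\,\Gamma(0,10).
\end{equation*}
Both sides are sums of nonnegative contributions of the separate trees. So we
may assume that this inequality holds, that $\T_0$ consists of one strip
$T_0$, and that $h=h_{T_0,10}\not\equiv0$. Below $o(1)$ is a quantity bounded
by a function of $\delta$ alone which tends to zero with $\delta$, and
$o(x)=o(1)x$. We shall reach a contradiction when $\delta$ is small.

\emph{Step 1. The weights.} Let $H_k=\sum_{T\in\T_k}h_{T,k+1}$. Then
$H_k\ge h$ and $\|H_k\|\le(1+11\delta)\|h\|$. As $(H_k-h)^2\le H_k^2-h^2$, we
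get $\|H_k-h\|=o(\|h\|)$.

From now on the letter $S$ is reserved for elements of $\T_9$. We denote by
$\ell_k(S)$ the width of the ancestor of $S$ in $\T_k$, and
$\ell_9(S)=\ell(S)$. Put $h_S=h_{S,10}$ and $\nu(S)=\|h_S\|/\Gamma(9,10)$. This
is a probability measure on $\T_9$. With $\tilde h=h/\|h\|$ we have
\begin{equation*}
\bigl\|h_S-\|h_S\|\tilde h\bigr\|^2
=2\|h_S\|\bigl(\|h_S\|-\langle h_S,\tilde h\rangle\bigr),
\end{equation*}
and the sum over $S$ of the last factors is at most $11\delta\|h\|$. By
Cauchy's inequality $\sum_S\|h_S-\nu(S)h\|=o(\|h\|)$.

Fix an order in $\T_9$ and let $X_S(\theta)$ be the part of $U_{S,10}(\theta)$
not covered by the preceding sets. The sets $X_S(\theta)\subset S(\theta)$
form a partition of $U_{T_0,10}(\theta)$, and $\sum_S(h_S-|X_S|)=H_9-h$. Let
$B(\theta)$ consist of $U_{T_0,1}(\theta)\setminus U_{T_0,10}(\theta)$ and of
all points which, for some $k$, belong to two of the sets $U_{T,k+1}(\theta)$,
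$T\in\T_k$. Then $|B(\theta)|\le\sum_k(H_k-h)(\theta)$.

We collect all errors in one measure $\sigma_\theta$ on $\R$. It is the sum of
Lebesgue measure on $B(\theta)$, of the masses
$\bigl||X_S(\theta)|-\nu(S)h(\theta)\bigr|$ at the points $g_S(\theta)$, and of
the masses $v_{T,5}$ at the points $g_T(\theta)$, $T\in\T_4$. Put $H=H_4$ and
$e(\theta)=\sigma_\theta(\R)+H(\theta)-h(\theta)$. By the above,
$\|e\|\le\varepsilon_1\|H\|$ with $0<\varepsilon_1=o(1)$.

We call a measure $\sigma$ \emph{$\varepsilon$-small at $(S,\theta)$} if
$\sigma(P)\le\varepsilon|P|$ for all intervals $P\supset S(\theta)$. Since the
sets $X_S(\theta)$ are disjoint, lemma \ref{lmCover} gives
\begin{equation}\label{eqWeak}
h(\theta)\,\nu\{S:\sigma\text{ is not $\varepsilon$-small at }(S,\theta)\}
\le2\sigma(\R)/\varepsilon+e(\theta).
\end{equation}

\emph{Step 2. The choice of an interval.} The function $H$ is continuous, and
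\begin{equation*}
\int_0^\infty\!\!\int_{\{H>\lambda\}}\Bigl(H+\frac e{\varepsilon_1}\Bigr)
d\theta\,d\lambda\le2\|H\|^2=c\int_0^\infty\lambda\,|\{H>100\lambda\}|\,d\lambda.
\end{equation*}
Hence for some $\lambda>0$ the closure $I$ of some component of
$\{H>\lambda\}$ satisfies $\int_I(H+e/\varepsilon_1)\le c\lambda|I_*|$, where
$I_*=\{\theta\in I:H>100\lambda\}$. Thus
\begin{equation}\label{eqInterval}
|I_*|\ge c|I|,\qquad\int_Ih\le c\lambda|I|,\qquad\int_Ie=o(\lambda|I|).
\end{equation}
If $I\ne\Theta$, let $\Lambda$ be the value at an end of $I$ where
$H=\lambda$. If $I=\Theta$, let $\Lambda=\Phi_0$. In both cases
\begin{equation}\label{eqLambda}
|\Lambda u|\le\|u\|_I,\qquad\sum_{T\in\T_4}|U_{T,5}(\Lambda)|\le\lambda;
\end{equation}
in the second case the sum is at most $V(4,5)\le\inf e$. We put
$\mu=\lambda\nu$.

\emph{Step 3. Good angles.} We call $G\subset I$ \emph{$\varepsilon$-full at
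$\theta$} if $\theta\in G$ and $|K\setminus G|\le\varepsilon|K|$ for all
intervals $K$ with $\theta\in K\subset I$. For $\varepsilon\le1$ this fails on
a set of length at most $3|I\setminus G|/\varepsilon$, by lemma \ref{lmCover}.
Define sets $I\supset G_0(S)\supset\dots\supset G_3(S)$ as follows:
\begin{itemize}
\item $\theta\in G_0(S)$ if $e(\theta)\le\lambda/2$ (so that
$h(\theta)\ge\lambda/2$) and $\sigma_\theta$ is $o(1)$-small at $(S,\theta)$;
\item $\theta\in G_1(S)$ if $G_0(S)$ is $o(1)$-full at $\theta$;
\item $\theta\in G_2(S)$ if $\theta\in G_1(S)$ and the measure with masses
$\mu(S')$ at the points $g_{S'}(\theta)$, where $S'$ runs over the strips with
$\theta\notin G_1(S')$, is $o(1)$-small at $(S,\theta)$;
\item $\theta\in G_3(S)$ if $G_2(S)$ is $o(1)$-full at $\theta$.
\end{itemize}
We call $S$ \emph{regular} if $|I\setminus G_3(S)|\le o(|I|)$. The five
thresholds $o(1)$ are fixed one after another, each as the square root of the
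bound for the preceding error. By (\ref{eqWeak}) and (\ref{eqInterval}) each
condition discards a set of pairs $(S,\theta)$ of measure $o(1)$ with respect
to $\nu\times d\theta/|I|$. So the irregular strips have $\nu$-measure $o(1)$.

Let $\theta\in G_0(S)$. For $k\le7$ and any $S'$ we have
\begin{equation}\label{eqSize}
\ell_{k+2}(S')\le4\delta\max\{\ell_k(S),\,|g_{S'}(\theta)-g_S(\theta)|\}.
\end{equation}
Indeed, otherwise $\ell_{k+1}(S')$ exceeds four times this maximum. Then $S$
and $S'$ have different ancestors in $\T_k$, and $S(\theta)$ lies in the
sections of the ancestors of both in $\T_{k+1}$. This gives
$S(\theta)\subset B(\theta)$, contrary to the smallness of $\sigma_\theta$.

Let also $\rho\ge\ell_6(S)$, and let $P\subset U_{T_0,1}(\theta)$ be an interval
within distance $c\rho$ of $g_S(\theta)$. By (\ref{eqSize}) all strips $S'$
whose sections meet $P$ have width $o(\rho)$. The disjoint sets
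$X_{S'}(\theta)$ cover $P\setminus B(\theta)$, and $\sigma_\theta(P)=o(\rho)$.
Therefore
\begin{equation}\label{eqMass}
h(\theta)\,\nu\{S':g_{S'}(\theta)\in P\}=|P|+o(\rho).
\end{equation}

\emph{Step 4. Few strips pass through a given one.} We say that $S'$
\emph{sweeps} $S$ on an interval $K\subset I$ if their parents are different
and the range of $g_{S'}-g_S$ on $K$ contains $[0,\ell(S)]$. We claim that if
$|K\setminus G_0(S)|=o(|K|)$, then for every $D>0$
\begin{equation}\label{eqSweep}
\mu\{S':S'\text{ sweeps $S$ on }K,\ \|g_{S'}-g_S\|_K\le D\}=o(D).
\end{equation}

For $\theta\in G_0(S)$ all points $x\in S(\theta)$, except a set of length
$o(\ell(S))$, satisfy
\begin{equation}\label{eqPoint}
x\notin B(\theta),\qquad\sigma_\theta([x-r,x+r])\le r\quad\text{for all }r>0.
\end{equation}
For $r\ge\ell(S)$ this follows from the smallness of $\sigma_\theta$. For
smaller $r$ we apply lemma \ref{lmCover} to the restriction of $\sigma_\theta$
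to the double of $S(\theta)$. By Fubini's theorem there are $s\in[0,\ell(S)]$
and a compact set $G\subset K\cap G_0(S)$ with $|K\setminus G|=o(|K|)$ such
that $x(\theta)=g_S(\theta)+s$ satisfies (\ref{eqPoint}) for $\theta\in G$.

Let $S'$ belong to the set in (\ref{eqSweep}). We have
$S(\theta)\cap S'(\theta)\subset B(\theta)$, so $x(\theta)\notin S'(\theta)$
for $\theta\in G$. Hence $g_{S'}-x$ vanishes at a point of some component $Z$
of $K\setminus G$. Fix an end $\theta\in G$ of $Z$ and put $r=aD|Z|/|K|$. By
(\ref{eqMarkov}), $\ell(S')<|g_{S'}(\theta)-x(\theta)|\le r$, and so
$X_{S'}(\theta)\subset[x(\theta)-2r,x(\theta)+2r]$. By (\ref{eqPoint}) the
strips corresponding to $Z$ have $\nu$-measure at most $5r/h(\theta)$, and
hence $\mu$-measure at most $10r$. Summation over $Z$ gives (\ref{eqSweep}).

\emph{Step 5. A regular strip has neighbours at every scale.} By
(\ref{eqInterval}) there is an absolute constant $b\ge1$ such that
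$h\le b\lambda$ on $I$ outside a set of length $|I|/(40a)$. Put $L=20b$. Let $S$
be regular, let $\rho\ge\ell_6(S)$, and suppose that
$[g_S(\theta)-4L\rho,g_S(\theta)+4L\rho]\subset U_{T_0,1}(\theta)$ for all
$\theta\in I$. We claim that
\begin{equation}\label{eqNeighbours}
\mu\,\mathcal{N}(S,\rho)\ge c\rho,
\end{equation}
where
\begin{equation*}
\mathcal{N}(S,\rho)=\{S':0<g_{S'}-g_S<3L\rho\text{ on }I,\
\|g_{S'}-g_S\|_I\ge\rho/2\}.
\end{equation*}

In this step \emph{mass} means $\mu/\rho$. Variable strips are denoted by
$S_1,S_2$, and $u_i=(g_{S_i}-g_S)/\rho$. Let $\theta\in G_0(S)$ and let
$P\subset[-4L,4L]$ be an interval. By (\ref{eqMass}) the strips with
$u_1(\theta)\in P$ have mass at most $2|P|+o(1)$, and at least $|P|/b-o(1)$ if
$h(\theta)\le b\lambda$. By (\ref{eqSize}) their parents have width $o(\rho)$.
So two of them have different parents whenever their functions $u_i$ differ
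somewhere by $1/4$.

A component $K$ of $\{\theta\in I:|u_1(\theta)|<4L\}$ will be called a
\emph{passage} of $S_1$. It is a \emph{transit} if $u_1(K)\supset[-1,1]$.

(a) Fix $\theta\in G_2(S)$. For strips with $|u_i(\theta)|<4L$ let $K_i$ be the
passage containing $\theta$. We say that $S_1$ and $S_2$ \emph{cross} if
$u_1-u_2$ takes both values $\pm1/4$ on $K_1\cap K_2$. Then the crossing pairs
have product mass $o(1)$. Indeed, we may suppose that $|K_1|\le|K_2|$. The
strips $S_1$ with $\theta\notin G_1(S_1)$ have mass $o(1)$. For any other
$S_1$ we apply (\ref{eqSweep}): the strip $S_2$ sweeps $S_1$ on $K_1$, and
$\|u_2\|_{K_1\cup K_2}\le c$ by (\ref{eqRemez}).

(b) For $\theta\in G_2(S)$ let $\mathcal{A}(\theta)$ be the set of strips $S_1$
for which $|u_1(\theta)|\le1/4$ and $K_1$ is a transit. Let
$S_1,S_2\in\mathcal{A}(\theta)$ and $|K_1|\le|K_2|$. If $|K_2|\ge16aL|K_1|$,
then $|u_2|\le1/2$ on $K_1\cap K_2$ by (\ref{eqMarkov}). Hence
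$K_1\subset K_2$ and the strips cross. Otherwise $S_2$ sweeps $S$ on the
interval
\begin{equation*}
I\cap\bigl[\theta-16aL|K_1|,\,\theta+16aL|K_1|\bigr],
\end{equation*}
and $|u_2|\le c$ there by (\ref{eqRemez}). For fixed $S_1$ such strips $S_2$
have mass $o(1)$ by (\ref{eqSweep}). Together with (a) this shows that the
square of the mass of $\mathcal{A}(\theta)$ is $o(1)$.

By (\ref{eqMarkov}) a transit $K$ contains an interval of length $|K|/(16aL)$
on which $|u_1|\le1/4$. If $K$ meets $G_3(S)$, then at least half of this
interval lies in $G_2(S)$. Let $t(\theta)$ be the mass of the strips having a
transit that contains $\theta$. It follows that
\begin{equation*}
\int_{G_3(S)}t(\theta)\,d\theta\le
32aL\int_{G_2(S)}\rho^{-1}\mu\mathcal{A}(\theta)\,d\theta=o(|I|).
\end{equation*}
Let $G=\{\theta\in G_3(S):t(\theta)\le1,\ h(\theta)\le b\lambda\}$, and let $G'$
be the set of points at which $G$ is $1/(6a)$-full. Then
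$|I\setminus G|\le|I|/(30a)$ and $|G'|\ge2|I|/5$.

(c) For $\theta\in G$ let $\mathcal{B}(\theta)$ be the set of strips $S_1$ with
the following property: $|u_1(\theta)|\ge2L$, and there is $\theta'\in G_0(S)$
such that $|u_1(\theta')|\le1$ and $|u_1|\le3L$ on the segment joining
$\theta$ and $\theta'$. We show that its mass is $o(1)$. Take
$S_1\in\mathcal{B}(\theta)$, say with $u_1(\theta)>0$; the other sign is
symmetric. The strips with $1\le u_2(\theta)\le L$ have mass at least
$19-o(1)$. Discard those for which $K_2$ is a transit or
$|u_2(\theta')|\le2$. A mass of at least 9 remains. For a remaining strip
$u_2>-1$ on $K_2$. So either $\theta'\in K_2$ and $u_2(\theta')>2$, or $K_2$
ends between $\theta$ and $\theta'$ at a point where $u_2=4L$. In both cases
$S_2$ crosses $S_1$, and we apply (a).

Now let $\|u_1\|_I\ge3L$, and let $K$ be a component of
$\{\theta\in I:|u_1|<3L\}$ which contains a point $\theta'\in G'$ with
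$|u_1(\theta')|\le1$. At one end of $K$ we have $|u_1|=3L$. By
(\ref{eqMarkov}), $|u_1|\ge2L$ on a part of $K$ of length $|K|/(3a)$. At least
half of this part lies in $G$, and there $S_1\in\mathcal{B}(\theta)$. Therefore
\begin{equation*}
\int_{G'}\mu\{S_1:\|u_1\|_I\ge3L,\ |u_1(\theta')|\le1\}\,d\theta'
\le6a\int_G\mu\mathcal{B}(\theta)\,d\theta=o(\rho|I|).
\end{equation*}
Fix $\theta'\in G'$ at which the integrand is $o(\rho)$. The strips with
$1/2\le u_1(\theta')\le1$ and $\|u_1\|_I<3L$ have mass at least $1/(2b)-o(1)$.
Those for which $u_1$ vanishes somewhere on $I$ sweep $S$ on $I$, and have mass
$o(1)$ by (\ref{eqSweep}). This proves (\ref{eqNeighbours}).

\emph{Step 6. A chain with two small projections.} Let $\tau_\theta$ be the
measure with masses $|U_{T,5}(\Lambda)|$ at the points $g_T(\theta)$,
$T\in\T_4$. Let $\tau'_\theta$ have the masses $\mu(S)$ at the points
$g_S(\theta)$, for irregular $S$. If $\theta\in I_*$ and
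$e(\theta)\le\lambda/2$, then $h(\theta)\ge99\lambda$. By (\ref{eqWeak}) and
(\ref{eqLambda}), $\tau_\theta$ is then $\frac12$-small at $(S,\theta)$ outside a
set of $\nu$-measure $1/20$. Also $\tau'_\theta(\R)=o(\lambda)$. By
(\ref{eqWeak}), (\ref{eqInterval}) and Fubini's theorem there are a regular
strip $S_0$ and a set $G_*\subset G_0(S_0)$, $|G_*|\ge|I_*|/2$, such that for
$\theta\in G_*$ the measure $\tau_\theta$ is $\frac12$-small and
$\tau'_\theta$ is $o(1)$-small at $(S_0,\theta)$.

Put $R=\ell_2(S_0)$ and $\mathcal{D}=\{S:\|g_S-g_{S_0}\|_I\le10LR\}$. Using any
$\theta\in G_*$ we see that the irregular strips of $\mathcal{D}$ have
$\mu$-measure $o(R)$, and by (\ref{eqSize}) that $\ell_4(S)=o(R)$ for
$S\in\mathcal{D}$. Let $S$ be regular, $\|g_S-g_{S_0}\|_I\le6LR$ and
$\ell_6(S)\le\rho\le R$. Since $10LR\le10L\delta\ell_1(S_0)$, step 5 applies.
Moreover $\mathcal{N}(S,\rho)\subset\mathcal{D}$. So $\mathcal{N}(S,\rho)$
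contains a regular strip as soon as $\rho$ exceeds some $o(R)$.

Starting from $S_0$ we define a chain. Let $\rho_i$ be the least of the numbers
$2^l\ell_6(S_i)$, $l\ge0$, for which $\mathcal{N}(S_i,\rho_i)$ contains a
regular strip, and let $S_{i+1}$ be such a strip. We stop at the first $n$ for
which $\rho_0+\dots+\rho_{n-1}\ge R$. By induction $\rho_i=o(R)$ and
$\|g_{S_i}-g_{S_0}\|_I\le6LR$. The mean values $x_i$ of $g_{S_i}$ over $I$
satisfy $c\rho_i\le x_{i+1}-x_i\le3L\rho_i$, by (\ref{eqMarkov}).

We call the $i$-th link \emph{long} if $\rho_i>\ell_6(S_i)$. In this case all
strips of $\mathcal{N}(S_i,\rho_i/2)$ are irregular. Their mean values lie in
$[x_i,x_i+3L\rho_i]$, and their $\mu$-measure is at least $c\rho_i$. Apply lemma
\ref{lmCover} to the distribution of the mean values of the irregular strips
of $\mathcal{D}$. It shows that the union of these intervals has length $o(R)$.
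They contain the nonoverlapping intervals $[x_i,x_{i+1}]$, and so
\begin{equation}\label{eqLong}
\sum_{\text{long links}}\rho_i=o(R).
\end{equation}

The function $u=g_{S_n}-g_{S_0}$ is positive on $I$, with mean value at least
$cR$. By (\ref{eqRemez}) there is $\theta\in G_*$ with $u(\theta)\ge cR$. Let
$\Phi$ be one of the two functionals $\Lambda$ and
$g\mapsto g(\theta)-\Lambda g$; the second is of the form
(\ref{eqFunctionals}). If the $i$-th link is not long, the segment joining
$\Phi g_{S_i}$ and $\Phi g_{S_{i+1}}$ has length at most
$6L\ell_6(S_i)\le\ell_5(S_i)/2$. By (\ref{eqForest}) it lies in
$U_{T,5}(\Phi)$, where $T\in\T_4$ is the ancestor of $S_i$. With
(\ref{eqLong}) this gives
\begin{equation*}
|\Phi u|\le\sum_T|U_{T,5}(\Phi)|+o(R),
\end{equation*}
where each ancestor $T\in\T_4$ of the chain is counted once. The sequence
$g_{S_i}(\theta)$ increases and $\ell_4(S_i)=o(R)$. So $S_0(\theta)$ and all
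the points $g_T(\theta)$ lie in an interval $P$ of length $u(\theta)+o(R)$.
Adding the estimates for the two functionals we obtain
\begin{equation*}
u(\theta)\le\tau_\theta(P)+\sigma_\theta(P)+o(R)\le\tfrac12u(\theta)+o(R).
\end{equation*}
This contradicts $u(\theta)\ge cR$, and lemma \ref{lmMain} follows.

\medskip
We fix this $\delta$ and define the absolute constants
\begin{equation}\label{eqConstants}
\kappa=\tfrac12\log_{10}(1+\delta),\qquad q_0=1+\frac\kappa3,\qquad
\frac1{p_0}=\frac12+\frac1{2q_0}.
\end{equation}
The \emph{depth} of a cube in a family $\F$ is the number of cubes of $\F$
which contain it.

\begin{lemma}\label{lmDeep}
Let $\F$ be a finite family of cubes and $J\ge1$. The union of the sets $Q^*$
over all cubes $Q$ of depth at least $J$ in $\F$ has measure at most
$cJ^{-1-\kappa}\varphi(\F)$.
\end{lemma}

{\bf Proof.} By (\ref{eqStar}) we may assume that $J$ is a large integer. Put
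$\eta=2^{-[\sqrt J]}$ and $\Sigma=4\varphi(\F)/J$, and let $m=10^n$ be the
largest power of ten not exceeding $\sqrt J/8$. For at least $J/4$ integers
$j\in[J/2,J]$ the cubes of $\F$ of depth $j$ form a family with
$\varphi\le\Sigma$. Taking every $[\sqrt J]$-th of these integers we get nested
families $\F_0,\dots,\F_m$ with $\varphi(\F_k)\le\Sigma$. The cubes of $\F_0$
have side at most $\eta$, and from one family to the next the side is
multiplied by at most $\eta$. It suffices to estimate the union of $Q^*$,
$Q\in\F_m$.

For $|y|<t$ the sphere of radius $t$ with centre $y$ meets the ray in the
direction $\omega$ at the distance
\begin{equation*}
F(y,t,\omega)=y\cdot\omega+\sqrt{t^2-|y|^2+(y\cdot\omega)^2}
\end{equation*}
from the origin. Let $\T_k$ be the set of pairs $T=(Q,Y)$, where $Q\in\F_k$ and
$Y$ is a dyadic interval of length $\ell(Q)$ which meets $E$. Parents are
defined by inclusion. Let $t_Y$ be the left end of $Y$, and let $y_Q$ be the
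centre of $Q$ measured from the centre of its ancestor in $\F_0$, so that
$|y_Q|\le c\eta$. For orthonormal $e_1,e_2\in\R^d$ put
\begin{equation*}
g_T(\theta)=F(y_Q,t_Y,e_1\cos\theta+e_2\sin\theta),\qquad\ell(T)=c_1\ell(Q).
\end{equation*}
The gradient of $F$ in $(y,t)$ is bounded. So if $c_1=c_1(d)$ and then $J$ are
large, this is a $\delta$-forest, and the sections of the strips $(Q,Y)$ cover
the traces of $Q^*$ on the corresponding rays. We use polar coordinates about
the centre of each cube of $\F_0$ and average over $e_1,e_2$. It follows that
\begin{equation}\label{eqPolar}
\Bigl|\bigcup_{Q\in\F_m}Q^*\Bigr|\le c\sup_{e_1,e_2}\Gamma(0,m).
\end{equation}

We have
\begin{equation}\label{eqGammaV}
\Gamma(k,k+1)\le c\Sigma,\qquad V(k,k+1)\le c\eta^\gamma\Sigma.
\end{equation}
The first inequality follows from $\sum_{\T_k}\ell(T)\le c\varphi(\F_k)$. To
prove the second, consider the children $(Q',Y')$ of $(Q,Y)\in\T_k$. The
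function $\Phi_0F=\sqrt{t^2-|y|^2+(y\cdot e_1)^2}$ has gradient $O(\eta)$ in
$y$. So all children with $Y'$ in one dyadic interval of length $\eta\ell(Q)$
contribute together at most $c\eta\ell(Q)$. The total is at most
$c\sum_Q\varphi(\eta\ell(Q))\le c\eta^\gamma\Sigma$. For the other functionals
in (\ref{eqFunctionals}) we have $\partial_t\Phi F=O(\eta)$ uniformly, because
$\partial_tF=1+O(\eta)$. So all children with a given $Q'$ and with $Y'$ in one
dyadic interval of length $\ell(Q')/\eta$ contribute at most $c\ell(Q')$. The
total is at most $c\sum_{Q'}\eta\varphi(\ell(Q')/\eta)\le c\eta^\gamma\Sigma$.

If $\delta\Gamma(0,m)\le\max_kV(k,k+1)$, then
$\Gamma(0,m)\le c\eta^\gamma\Sigma\le cJ^{-\kappa}\Sigma$. In the opposite case
apply lemma \ref{lmMain} to the generations $0,m/10,2m/10,\dots,m$; recall that
$V(j,k)$ decreases in $k$. We get $j$ with
$\Gamma(j,j+m/10)\ge(1+\delta)\Gamma(0,m)$. The lemma applies again between
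these two generations. After $n$ repetitions we find $k$ with
$\Gamma(k,k+1)\ge(1+\delta)^n\Gamma(0,m)$. Since
$(1+\delta)^n=m^{2\kappa}\asymp J^\kappa$, (\ref{eqGammaV}) again gives
$\Gamma(0,m)\le cJ^{-\kappa}\Sigma$. It remains to use (\ref{eqPolar}).

\medskip
Let $\ell_0$ be the largest power of two with $\sqrt d\,\ell_0\le1/8$, and let
$s=1-\gamma/2$. For a family $\F$ denote by $n_\F(x)$ the largest number of its
cubes met by one sphere with centre $x$ and radius in $E$.

\begin{lemma}\label{lmCounting}
Let $\F$ be a finite family of subcubes of a cube $Q_0$ of side $\ell_0$.
Suppose that each cube $R\subset Q_0$ contains, for each $\ell$, at most
$(\ell(R)/\ell)^s$ cubes of $\F$ of side $\ell$. Then
$\int n_\F^{q_0}\,dx\le c\varphi(\F)$.
\end{lemma}

{\bf Proof.} For cubes $R,Q'\subset Q_0$ put
\begin{equation*}
\psi(R)=\sum_{\substack{Q\in\F,\ Q\subset3R\\ \ell(Q)\le\ell(R)}}
\frac{\ell(Q)}{\ell(R)},\qquad
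\Psi(Q')=\sum_{Q'\subset R\subset Q_0}\psi(R).
\end{equation*}
Since $s<1$, we have $\psi\le c_2$. By (\ref{eqGauge}),
$\sum_R\psi(R)\varphi(\ell(R))\le c\varphi(\F)$. Hence the finite families
$\mathcal{R}_i=\{R:2^{-i-1}c_2<\psi(R)\le2^{-i}c_2\}$, $i\ge0$, satisfy
$\varphi(\mathcal{R}_i)\le c2^i\varphi(\F)$.

Given $J\ge1$, let $\F'$ consist of the cubes of $\F$ whose depth in
$\mathcal{R}_i$ is less than $2^{i(1-\kappa/2)}J$ for every $i$. Then
$\Psi\le cJ$ on $\F'$. By lemma \ref{lmDeep}, $n_\F=n_{\F'}$ outside a set of
measure at most
\begin{equation*}
c\sum_{i\ge0}\bigl(2^{i(1-\kappa/2)}J\bigr)^{-1-\kappa}2^i\varphi(\F)
\le cJ^{-1-\kappa}\varphi(\F).
\end{equation*}

Let $Q,Q'\in\F$ have centres $y,y'$, and let $\ell(Q')\le\ell(Q)$,
$D=|y-y'|$. Suppose that a sphere with centre $x=y'+r\omega$ and radius in $E$
meets both cubes. Then $r$ is within $c\ell(Q')$ of $E$, and
$|2r\omega\cdot(y-y')-D^2|\le c\ell(Q)$. Since $D\le1/8$ and $r\ge7/8$, the set
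of such $x$ has measure at most $c\varphi(\ell(Q'))\ell(Q)/(\ell(Q)+D)$. The
cube $Q$ is counted in $\psi(R)$ for some $R\supset Q'$ with
$\ell(R)\le c(\ell(Q)+D)$. Summing over pairs we get
\begin{equation*}
\int n_{\F'}^2\,dx\le c\sum_{Q'\in\F'}\varphi(\ell(Q'))\Psi(Q')\le cJ\varphi(\F).
\end{equation*}
For $\lambda\ge1$ the choice $J=\lambda^{2/(2+\kappa)}$ now gives
\begin{equation*}
|\{n_\F>\lambda\}|\le c\bigl(J^{-1-\kappa}+J\lambda^{-2}\bigr)\varphi(\F)
\le c\lambda^{-1-\kappa/(2+\kappa)}\varphi(\F).
\end{equation*}
Also $|\{n_\F>0\}|\le c\varphi(\F)$ by (\ref{eqStar}). As
$q_0<1+\kappa/(2+\kappa)$, the lemma follows.

\medskip
We can now add atoms of different sizes. Grouping them by density, as we do
below, is an idea of Y.~Heo, F.~Nazarov and A.~Seeger \cite{HNS}.

\begin{lemma}\label{lmAtoms}
For any finite family $\W$ of distinct cubes of side at most $\ell_0$ and any
atoms $b_W$
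\begin{equation*}
\Bigl\|M_E\sum_{W\in\W}b_W\Bigr\|_{p_0}^{p_0}\le c\varphi(\W).
\end{equation*}
\end{lemma}

{\bf Proof.} The radii are less than 2, so we may assume that all cubes lie in
one cube $Q_0$ of side $\ell_0$. For $W\in\W$ let $R(W)$ be the largest cube
$R$, $W\subset R\subset Q_0$, which contains at least $(\ell(R)/\ell(W))^s$
cubes of $\W$ of side $\ell(W)$. For $i\ge0$ let $\F_i$ be the family of the
cubes $R(W)$ with $\ell(R(W))=2^i\ell(W)$. For $R\in\F_i$ let $b_{i,R}$ be the
sum of $b_W$ over the cubes $W\subset R$ of side $2^{-i}\ell(R)$. All these
cubes have $R(W)=R$, so each atom is used exactly once.

Each $b_{i,R}$ contains at least $2^{is}$ atoms. By the maximality of the cubes
$R(W)$, the family $\F_i$ therefore satisfies the hypothesis of lemma
\ref{lmCounting}. By (\ref{eqGauge}),
$\varphi(\F_i)\le2^{i(1-\gamma-s)}\varphi(\W)=2^{-i\gamma/2}\varphi(\W)$.
Cauchy's inequality gives
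\begin{equation*}
M_E\sum_{R\in\F_i}b_{i,R}\le
n_{\F_i}^{1/2}\Bigl(\sum_{R\in\F_i}(M_Eb_{i,R})^2\Bigr)^{1/2}.
\end{equation*}
By H\"older's inequality and lemmas \ref{lmL2} and \ref{lmCounting}, the
$L^{p_0}$ norm of the right side is at most
$c\bigl(2^{-i\gamma/2}\varphi(\W)\bigr)^{1/(2q_0)}\varphi(\W)^{1/2}$. We sum
over $i$ and use (\ref{eqConstants}).

\medskip
{\bf Proof of theorem \ref{thMain}.} Now $E\subset(0,\infty)$ is arbitrary. The
lower bound is the known test from \cite{SWW97}. Take $0\le f\le1$ equal to 1
for $|x|\le2^{j+1}$ and to 0 for $|x|\ge2^{j+2}$. For each $i\ge0$ we have
$M_Ef\ge c2^{-i(d-1)}$ on a set of measure at least
$c2^{jd}2^{i(d-1)}N(E_{j+i},2^{-i})$. This gives the sum in
(\ref{eqCondition}).

Let $C_{p,q}(E)<\infty$; note that $C_{p,q}(E)\ge1$. Put
$\gamma=\frac12\min\{\beta,1-\beta\}$ and
\begin{equation*}
\tilde w_k(i)=\sum_{i'\ge0}2^{-\gamma|i-i'|}w_k(i'),\qquad
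\varphi_k(2^{-i})=2^{-i(1-\beta)}\tilde w_k(i).
\end{equation*}
If $E_k\ne\varnothing$, then $E_k$ and $\varphi_k$ satisfy (\ref{eqGauge}).
Minkowski's inequality, applied to the sum over $i-i'$, shows that for all $j$
\begin{equation}\label{eqTilde}
\bigl\|\{\tilde w_{j+i}(i)\}_{i\ge0}\bigr\|_{\ell^{q/p}}\le cC_{p,q}(E)^p.
\end{equation}

Let $f$ be continuous with compact support, and let $\Omega_m$ be the set where
its dyadic Hardy--Littlewood function exceeds $2^m$. Following \cite{KK}, we
split this set by the largest scale at which the level is exceeded:
$\Omega_{m,j}$ is the union of those maximal dyadic cubes with mean value of
$|f|$ above $2^m$ which have side $2^j$, $j\in\mathbb{Z}$. By the maximal
theorem
\begin{equation}\label{eqLevels}
\sum_{m,j}2^{mp}|\Omega_{m,j}|=\sum_m2^{mp}|\Omega_m|\le c\|f\|_p^p.
\end{equation}
We use the usual Calder\'on--Zygmund decomposition with moments. Let $f_m=f$
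outside $\Omega_m$, and on each maximal cube let $f_m$ be the orthogonal
projection of $f$ onto polynomials of degree less than $d$. Then
$|f_m|\le c2^m$, and $f_m=f$ for large $m$. For each $n\in\mathbb{Z}$ we have
everywhere
\begin{equation*}
f=f_n+\sum_{m\ge n}\sum_jb_{m,j},\qquad
b_{m,j}=(f_{m+1}-f_m)\mathbf{1}_{\Omega_{m,j}}.
\end{equation*}
On each cube of $\Omega_{m,j}$ the function $b_{m,j}$ is orthogonal to these
polynomials.

Fix $n$, and let $M_k$ be the maximal operator with the set of radii $2^kE_k$.
The terms with $2^j>\ell_02^k$ contribute nothing to $M_kf$ outside the union
of suitable dilates of the cubes of $\Omega_n$. This union does not depend on
$k$ and has measure at most $c|\Omega_n|$. We group the other terms by the
level at which they act. Let $F_{k,l}$ be the finite sum of $b_{m,j}$ over the
pairs
\begin{equation}\label{eqPairs}
m\ge n,\qquad2^j\le\ell_02^k,\qquad m-(k-j)(d-1)=l.
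\end{equation}
After dilation by $2^{-k}$ the function $F_{k,l}$ becomes $c2^l$ times a sum of
atoms. Their cubes are distinct, because $j$ determines $m$. Since
$d-1+\beta=(d-1)p$, we have
$2^{kd}\varphi_k(2^{j-k})=2^{jd}2^{(m-l)p}\tilde w_k(k-j)$. So (\ref{eqStar})
and lemma \ref{lmAtoms} give
\begin{equation*}
|\{M_kF_{k,l}>0\}|\le c\Sigma_{k,l},\qquad
|\{M_kF_{k,l}>\lambda2^l\}|\le c\lambda^{-p_0}\Sigma_{k,l},
\end{equation*}
where $\Sigma_{k,l}$ is the sum of $2^{(m-l)p}\tilde w_k(k-j)|\Omega_{m,j}|$
over the pairs (\ref{eqPairs}).

Fix $r\in(p,p_0)$. We use the first estimate for $l\ge n$. For $l<n$ we use the
second with $\lambda=2^{(n-l)r/p_0}$; the sum of the corresponding numbers
$\lambda2^l$ is at most $c2^n$. Adding all exceptional sets and writing
$k=j+i$, we obtain
\begin{multline*}
2^{np}|\{M_Ef>c2^n\}|\le c2^{np}|\Omega_n|\\
+c\sum_{m,j}2^{mp}|\Omega_{m,j}|\sum_{i\ge0}\tilde w_{j+i}(i)\,
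\chi\bigl(m-i(d-1)-n\bigr),
\end{multline*}
where $\chi(l)=\min\{2^{-lp},2^{l(r-p)}\}$ is summable over $\mathbb{Z}$.

Take the $\ell^{q/p}$ norm in $n$. On the left we get a quantity comparable to
$\|M_Ef\|_{L^{p,q}}^p$. On the right the shift of the level by $m-i(d-1)$ costs
nothing: by Young's inequality and (\ref{eqTilde}) the inner sum has norm at
most $cC_{p,q}(E)^p$ for all $m$ and $j$. The pieces $\Omega_{m,j}$ then
reassemble by (\ref{eqLevels}), and the theorem follows.


\section{Some consequences and examples}

Throughout this section $1<p<\min\{p_0,d/(d-1)\}$ and $\beta=(d-1)(p-1)$.

\subsection{The case of radii in one interval.}

The case $q=\infty$ of theorem \ref{thMain} is the conjecture
(\ref{eqConjecture}). If $E\subset[1,2]$, the sum in (\ref{eqCondition}) has at
most two nonzero terms, and so we also get the local part of the conjecture.

\begin{theorem}\label{thLocal}
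For every nonempty $E\subset[1,2]$
\begin{equation*}
\|M_E\|_{L^p\to L^p}\asymp\|M_E\|_{L^p\to L^{p,\infty}}\asymp
\sup_{0<\ell\le1}\bigl(\ell^\beta N(E,\ell)\bigr)^{1/p}.
\end{equation*}
\end{theorem}

Thus $M_E$ is of strong type $(p,p)$ exactly when $E$ has finite upper
Minkowski content of order $\beta$.

\subsection{Convergence almost everywhere.}

In our range of $p$ the regularity hypothesis can be dropped from
\cite[Corollary 1.3]{STW}.

\begin{theorem}\label{thConvergence}
Let $E=\{t_i\}$, where $t_i>0$ and $t_i\to0$. Then $A_{t_i}f\to f$ almost
everywhere for every $f\in L^p(\R^d)$ if and only if $C_{p,\infty}(E)<\infty$.
\end{theorem}

{\bf Proof.} Continuous functions with compact support are dense in $L^p$, and
for them the convergence holds everywhere. So the weak type $(p,p)$ of $M_E$ is
sufficient. It is also necessary by Stein's theorem \cite[Ch.~X, \S2]{Stein93}:
if a sequence of finite positive measures $\mu_i$ is supported in one compact
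set and $\sup_i|f*\mu_i|<\infty$ almost everywhere for each $f\in L^p$, then
this maximal operator is of weak type $(p,p)$. It remains to apply theorem
\ref{thMain}.

\subsection{Sets of Cantor type.}

Let $\alpha\ge0$ and let $C\subset[1,2]$ be a symmetric Cantor set whose $n$-th
generation consists of $2^n$ intervals of length
$(2^{-n}(n+1)^{-\alpha})^{1/\beta}$. Then
\begin{equation*}
N(C,\ell)\asymp\ell^{-\beta}\Bigl(\log\frac2\ell\Bigr)^{-\alpha}.
\end{equation*}
For $E=\bigcup_{k\in\mathbb{Z}}2^kC$ we have $w_k(i)\asymp(i+1)^{-\alpha}$. So
$M_E$ is always of weak type $(p,p)$, and for $q<\infty$ it acts from $L^p$ to
$L^{p,q}$ if and only if $\alpha q>p$. In particular, it is bounded in $L^p$
exactly when $\alpha>1$. The sufficient condition for general sets in
\cite[Proposition 1.2]{STW} requires $\alpha>p$.

Two cases are not settled here. The constant $p_0$ in (\ref{eqConstants}) is
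effective, but it is very close to 1 and we have not computed it; in the
finitely many dimensions $d<p_0/(p_0-1)$ our proof says nothing about
$p_0\le p<d/(d-1)$. Nor do we treat the limiting exponent $p=d/(d-1)$, for
which the conjectured conditions contain an additional logarithm
\cite{STW,RS}.


\end{document}
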